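\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}
\newcommand{\HH}{\mathcal H}
\newcommand{\RR}{\mathcal R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\gp}[1]{\langle #1\rangle}

\begin{document}
\title{Conjugacy classes and central extensions\\ of $2$-groups of finite exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every sufficiently large power $n$ of $2$ we construct an infinite $2$-generated simple group of exponent $n$ with exactly $n/2+1$ conjugacy classes. The construction alternates relations $h^n=1$ with relations that make elements of finite order conjugate. As a second application we find the Schur multiplier of the free Burnside group $B(m,n)$ for the same exponents. In contrast with the odd case it has torsion: it is the direct sum of a free abelian group and an elementary abelian $2$-group, both of countably infinite rank.
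\end{abstract}

\section{Introduction}

For large odd exponents, the methods created for the Burnside problem have long been used to build groups with prescribed properties. S.I.~Adian \cite{A} obtained non-abelian analogues of the rational numbers as central extensions of the free Burnside group $B(m,n)=F_m/F_m^n$. I.S.~Ashmanov and A.Yu.~Olshanskii \cite{AO} showed that the Schur multiplier of $B(m,n)$ is free abelian of countable rank for odd $n>10^{10}$, and S.I.~Adian and V.S.~Atabekyan \cite{AA} proved this for all odd $n\ge665$. For every large prime $p$, S.V.~Ivanov constructed an infinite $2$-generated group of exponent $p$ with exactly $p$ conjugacy classes \cite[Theorem 41.2]{O}.

In the periodic groups just mentioned all finite subgroups are cyclic. An infinite $2$-group of finite exponent cannot have this property. The groups $B(m,n)$ of large even exponent are infinite by the theorems of S.V.~Ivanov \cite{I} and I.G.~Lysenok \cite{L}, and R.~Coulon \cite{C2} has given a geometric proof. However, they contain arbitrarily long direct products of dihedral groups, and any further relation has to be compatible with these subgroups. In this paper we prove, for $2$-groups, counterparts of the theorems on conjugacy classes and on the multiplier.

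Throughout, $n\ge2^8$ is a power of $2$, and
$$D=\gp{c,d\mid c^n=d^2=(cd)^2=1}$$
is the dihedral group of order $2n$. The powers of $c$ are called rotations and the other elements reflections. The number $n_0$ below is an absolute constant, which we do not estimate.

\begin{theorem}\label{t1}
For every power of two $n\ge n_0$ there is an infinite group $G$ of exponent $n$ with the following properties.

1. $G$ is generated by an element $c$ of order $n$ and an involution.

2. Every element of $G$ is conjugate to a power of $c$, and $c^i$ is conjugate to $c^j$ exactly when $i\equiv\pm j\pmod n$. Thus $G$ has $n/2+1$ conjugacy classes.

3. Every element of $G$ is a product of two involutions, and $G$ is simple.

4. Every finite subgroup of $G$ embeds in a direct power of $D$.
\end{theorem}

We know of no earlier example of an infinite $2$-group with finitely many conjugacy classes, even without finite generation. We believe the question goes back to B.~Poizat. Torsion-free groups with two classes were constructed in \cite{HNN}, and finitely generated ones by D.V.~Osin \cite{Os}.

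\textbf{Remark 1.} A periodic group with finitely many classes has finite exponent. So constructions in which the exponents of the relations grow from step to step cannot give such an example.

\textbf{Remark 2.} Among groups of exponent exactly $n$ with property 4, the number $n/2+1$ is the least possible. This follows from the proof of Lemma \ref{alg}(b).

\begin{corollary}
For $n$ as in Theorem \ref{t1} there are simple groups of exponent $n$ with $n/2+1$ conjugacy classes in every infinite cardinality.
\end{corollary}
\begin{proof}
The exponent, property 2 and the first half of property 3 are first-order conditions. They imply simplicity, because a non-trivial normal subgroup contains an involution and hence all involutions. Apply the L\"owenheim--Skolem theorem.
\end{proof}

We turn to central extensions. The group $F_m/[F_m,F_m^n]$ is free of rank $m$ in the variety with the identity $[x^n,y]=1$. For odd $n\ge665$ its centre is free abelian \cite{AA}. Write $M^{(\omega)}$ for the direct sum of countably many copies of $M$.

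\begin{theorem}\label{t2}
Let $m>1$ and let $n\ge n_0$ be a power of two. Then the centre of $F_m/[F_m,F_m^n]$ is
$$F_m^n/[F_m,F_m^n]\simeq\Z^{(\omega)}\oplus(\Z/2\Z)^{(\omega)}.$$
\end{theorem}

\begin{corollary}
For these $m$ and $n$ the Schur multiplier of $B(m,n)$ is isomorphic to $\Z^{(\omega)}\oplus(\Z/2\Z)^{(\omega)}$.
\end{corollary}
\begin{proof}
By Hopf's formula the multiplier is the kernel of the natural map $F_m^n/[F_m,F_m^n]\to\Z^m$. This kernel contains the torsion subgroup, and modulo torsion it is a subgroup of infinite rank in $\Z^{(\omega)}$.
\end{proof}

We work with the geometric small cancellation theory of T.~Delzant and M.~Gromov \cite{DG}, as developed in \cite{C1,C2,DGO}. To make two elements conjugate we form an HNN-extension and then express the stable letter through the old generators. This device is Osin's \cite{Os}. For odd exponents, power relations are combined with other relations in \cite{O,CG}. The new point is to repeat this operation infinitely often with a fixed even exponent. We add conjugacies in an order that creates no new automorphisms of finite cyclic subgroups. We also carry along a short element of infinite order that normalizes no non-trivial finite subgroup, and we build the new relators from it.

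Section 2 contains the geometric estimates. Section 3 controls the finite subgroups of the quotients. For power relations its result and main devices are those of \cite{C2}, which builds on \cite{I,L}; we include a short proof covering both kinds of relations that we need. Section 4 describes the steps of the construction. Theorems \ref{t1} and \ref{t2} are proved in Sections 5 and 6.

\section{Basic concepts and geometric estimates}

We write $g^h=h^{-1}gh$ and $[g,h]=g^{-1}g^h$. Constants called absolute, and those implied by $O(\cdot)$, do not depend on $n$ or on the groups and spaces involved.

An element $g$ of infinite order in a hyperbolic group lies in a unique maximal virtually cyclic subgroup $E(g)$, which consists of the elements normalizing some $\gp{g^j}$, $j\ne0$. For $H=\gp g$ we also write $E(H)$. A virtually cyclic group $E$ has a largest finite normal subgroup $E_0$. If $E$ is infinite, then either $E=E_0\rtimes\Z$ (\emph{cyclic type}), or $E=P_1*_{E_0}P_2$ with $|P_i:E_0|=2$ (\emph{dihedral type}). We view $E/E_0$ as a subgroup of the infinite dihedral group $D_\infty$, whose translations are also called rotations. An element $h$ of infinite order is \emph{primitive} if it generates the rotation subgroup of $E(h)/E(h)_0$.

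Let $\HH$ be the class of hyperbolic groups that satisfy two conditions.

(D) Every virtually cyclic subgroup $E$, finite or infinite, has a homomorphism to some $D^k$ that is injective on $E_0$.

(N) If the elements $g_i=g^{h^i}$, $0\le i\le6$, generate a virtually cyclic subgroup, then so do $g$ and $h$.

\begin{lemma}\label{alg}
Let $G$ be a hyperbolic group satisfying {\rm(D)}.

{\rm(a)} Finite subgroups embed in powers of $D$. An infinite virtually cyclic subgroup $E$ embeds in some $(E/E_0)\times D^k$. If $h$ is primitive, then $\gp{h^n}$ is normal in $E(h)$ and depends only on $E(h)$.

{\rm(b)} If $g$ has finite order and $g^h\in\gp g$, then $g^h=g^{\pm1}$.

{\rm(c)} Suppose that $\gp{g_0,\dots,g_6}$ is virtually cyclic, where $g_i=g^{h^i}$. Then $\gp{g,h}$ is virtually cyclic if and only if
\begin{equation}\label{law} g_5=g_3g_1^{-1}g_3.\end{equation}
This is always the case when $\gp{g_0,\dots,g_5}$ is infinite.
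\end{lemma}
\begin{proof}
(a) The embeddings are immediate. All coordinates of $h^n$ except the first are trivial.

(b) Apply (D) to $\gp{g,h}$. Some coordinate is faithful on the cyclic $2$-group $\gp g$, and the assertion holds in $D$.

(c) Relation \eqref{law} holds in every dihedral group, because $h^2$ is a rotation. By (a) it holds in virtually cyclic subgroups of $G$. Conversely, \eqref{law} implies that $h$ normalizes the virtually cyclic group $\gp{g_1,\dots,g_4}$, so $\gp{g,h}$ is virtually cyclic. If $P=\gp{g_0,\dots,g_5}$ is infinite, then $P$ and $P^h$ lie in the same maximal virtually cyclic subgroup, which therefore contains $h$.
\end{proof}

Let $G$ act properly and cocompactly by isometries on a proper geodesic space $X$ that is $\delta$-hyperbolic in the four-point sense. Denote by $\|g\|$ the stable translation length. The \emph{axis} $Y_g$ of an element of infinite order is the union of the geodesics joining its two fixed points at infinity. The \emph{overlap} of two axes is the larger of the diameters of their nearest-point projections onto each other. We use two standard facts: $g$ moves points of $Y_g$ by at most $\|g\|+100\delta$, and the displacement of an isometry on a geodesic segment exceeds its maximum at the ends by at most $100\delta$.

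Let $A(\theta)$ be the supremum of the diameters of the sets
$$\{y\in X: |sy-y|\le\theta\text{ for all }s\in S\}$$
over the finite sets $S\subset G$ for which $\gp S$ is not virtually cyclic. We call the action \emph{$\sigma$-controlled} if $\delta>0$ can be chosen with $\delta\le\sigma$ and $A(500\delta)\le\sigma$. Condition (N) bounds Coulon's invariant $\nu(G,X)$ by $6$. Hence his local-to-global estimate \cite[Section 3]{C2} gives, for a $\sigma$-controlled action of a group in $\HH$,
\begin{equation}\label{acyl}A(\theta)=O(\theta+\sigma)\quad\text{for all }\theta\ge0.\end{equation}
In particular,
\begin{equation}\label{over}
\text{if }E(g)\ne E(g'),\text{ the overlap of }Y_g,Y_{g'}\text{ is }O(\|g\|+\|g'\|+\sigma).
\end{equation}

Let $\RR$ be a union of finitely many conjugacy classes of infinite cyclic subgroups of $G$. Let $\Delta(\RR)$ be the supremum of the overlaps of the axes of distinct members, and $T(\RR)$ the least stable length of their generators. Put $K=\gp{\RR}$ and $\bar G=G/K$. For $\varepsilon>0$, multiply the metric of $X$ by $\varepsilon$ and attach a hyperbolic cone of radius $\rho$ over a suitable neighbourhood of the axis of each $H\in\RR$. This gives the cone-off $\dot X$. Put $\bar X=\dot X/K$. The natural map $X\to\bar X$ is equivariant and $\varepsilon$-Lipschitz. We quote the small cancellation theorem.

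\begin{lemma}[{\cite[Section 6]{C1}, \cite[Theorem 5.3]{DGO}}]\label{sc}
There are positive absolute constants $\varepsilon_0\le1$, $L\ge1$, $\delta_1$ and $\rho\ge10^6\delta_1$ with the following property. Suppose that $\delta\le\sigma$ and
\begin{equation}\label{cond}
\varepsilon(\sigma+\Delta(\RR))\le\varepsilon_0,\qquad\varepsilon T(\RR)\ge L.
\end{equation}

{\rm(a)} The space $\bar X$ is proper, geodesic and $\delta_1$-hyperbolic, and $\bar G$ acts on it properly and cocompactly. Distinct apices of cones are at least $2\rho$ apart. The stabilizer in $\bar G$ of the apex of $H$ is $E(H)/H$.

{\rm(b)} If $y\in\dot X$ is at least $\rho/2$ from all apices, then its ball of radius $\rho/20$ maps isometrically onto the corresponding ball of $\bar X$, and every non-trivial element of $K$ moves $y$ by at least $\rho/5$.

{\rm(c)} $K$ is the free product of a set of representatives of the $K$-conjugacy classes in $\RR$. In particular, $K$ is free.
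\end{lemma}

Theorem 5.3 of \cite{DGO} says that $K$ is the free product of some members of $\RR$, and that its elements outside the members of $\RR$ are loxodromic on $\dot X$. Applying the second assertion to the family of $K$-conjugates of the free factors shows that every class is represented, as stated in (c).

\begin{lemma}\label{est}
There are absolute constants $\sigma_1\ge2$ and $\kappa>0$ with the following property. Let $G\in\HH$ have a $\sigma$-controlled action and let \eqref{cond} hold. Suppose that $\|g\|\ge l$ for all $g$ of infinite order lying in no $E(H)$, $H\in\RR$. Then the action on $\bar X$ is $\sigma_1$-controlled, and $\|\bar g\|\ge\kappa\min(1,\varepsilon l)$ for all $\bar g\in\bar G$ of infinite order.
\end{lemma}
\begin{proof}
We follow \cite{C1}. The radial projection $\pi$ of $\dot X$ minus its apices onto $\varepsilon X$ is equivariant and moves points by at most $\rho$. On paths that stay $\rho/4$ away from the apices it increases length by at most an absolute factor $B$. Put $\theta=600\delta_1$.

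Suppose that the elements of a set generating an infinite subgroup of $\bar G$ all move a point $\bar y$ by at most $\theta$. Then $\bar y$ is at least $\rho/2$ from all apices, since otherwise they would fix an apex. Let $y\in\dot X$ lie over $\bar y$. By Lemma \ref{sc}(b), an element moving $\bar y$ by at most $\theta$ has exactly one preimage in $G$ moving $y$ by at most $\rho/20$. This \emph{short preimage} moves $y$ by at most $\theta$, and $\pi(y)$ by at most $2B\theta$.

Let $\gp{\bar S}$ not be virtually cyclic, and let $\bar S$ move $\bar y$ and $\bar z$ by at most $500\delta_1$. Then it moves all points of $[\bar y,\bar z]$ by at most $\theta$. Lift this segment to a path from $y$ to $z$. By uniqueness, the short preimages of the elements of $\bar S$ are constant along the path. They generate a group that is not virtually cyclic, so \eqref{acyl} gives $|\pi(y)-\pi(z)|=O(B\theta+\varepsilon\sigma)$ in $\varepsilon X$. Hence $|\bar y-\bar z|=O(1)$.

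Now let $0<\|\bar g\|<\delta_1$, $j=\lfloor\delta_1/\|\bar g\|\rfloor$ and $\bar y\in Y_{\bar g}$. The elements $\bar g,\dots,\bar g^j$ move $\bar y$ by at most $\theta$. If $g$ is the short preimage of $\bar g$, then by induction $g^i$ is the short preimage of $\bar g^i$ for $i\le j$. The element $g$ has infinite order and lies in no $E(H)$. Therefore $j\varepsilon l\le2B\theta$, and $\|\bar g\|\ge\delta_1/2j\ge\varepsilon l/(2400B)$.
\end{proof}

\begin{lemma}\label{surv}
Let $y\in G$ have infinite order, and let $\RR'$ be the conjugacy class of $H=\gp{y^N}\notin\RR$, where $N\ge1$. If $\RR\cup\RR'$ satisfies \eqref{cond}, then $\bar y\in\bar G$ has infinite order and $E(\bar y)$ is the image of $E(y)$.
\end{lemma}
\begin{proof}
Put $K'=\gp{\RR\cup\RR'}$. By Lemma \ref{sc}(c), $K'/K$ is the free product of representatives of the $K'$-conjugacy classes in $\RR'$. We may assume that $H$ is one of them, so $\bar y$ has infinite order. If $\bar g\in E(\bar y)$, then the images of $H^g$ and $H$ meet non-trivially in this free product. Hence $H^g=H^k$ for some $k\in K'$, and the image of $k$ lies in the image of $H$. Since $gk^{-1}\in E(y)$, the assertion follows.
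\end{proof}

\section{Finite subgroups of the quotient groups}

In this section $G\in\HH$, the family $\RR$ satisfies \eqref{cond}, and one of the following holds:

(i) $E(H)=H$ for all $H\in\RR$;

(ii) every $H\in\RR$ has the form $\gp{h^n}$ with $h$ primitive.

Let $\bar E_v=E(H)/H$ be the stabilizer of an apex $v\in\bar X$. It is trivial in case (i). In case (ii), Lemma \ref{alg}(a) embeds it in $D\times D^k$. Here the first coordinate $q_v\colon\bar E_v\to D$ has kernel $E(H)_0$ and sends $h$ to $c$. The image of $h^{n/2}$ is a central involution of $\bar E_v$.

A finite subgroup $P\le\bar G$ is \emph{rotational at $v$} if $P\le\bar E_v$ and $q_v(P)$ contains a non-trivial rotation. It is \emph{tame} if it is rotational at no apex. In case (i) all finite subgroups are tame. A \emph{lift} of $P$ is a homomorphism $P\to G$ that is conjugate in $G$ to a section of $G\to\bar G$ over $P$. Restrictions of lifts are lifts. If $\varphi$ is a lift of $P^g$, then $p\mapsto\varphi(p^g)$ is a lift of $P$.

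\begin{lemma}\label{lift}
Every finite subgroup $P\le\bar G$ is a $2$-group.

{\rm(a)} If $P$ is rotational at $v$, then it fixes no other apex, and every finite subgroup containing $P$ fixes $v$.

{\rm(b)} $P$ has a lift if and only if it is tame. Any two lifts are conjugate in $G$.
\end{lemma}
\begin{proof}
First let $P$ have prime power order. Its preimage $\Gamma\le G$ is virtually free, so it acts on a tree $\mathcal T$ without inversions and with finite stabilizers \cite[IV.1.6]{DD}. The subgroup $K$ acts freely. Each $H\in\RR$ has an axis $\mathcal T_H$. For each apex, attach to the graph $\mathcal T/K$ the cone over the circle $\mathcal T_H/H$. By Lemma \ref{sc}(c) the resulting $2$-complex $Z$ is contractible. The group $P$ acts on $Z$, and by Smith's theorem \cite[VII.10]{B} the fixed set $Z^P$ is non-empty and connected.

Points of $\mathcal T$ over $(\mathcal T/K)^P$ have stabilizers in $\Gamma$ that map isomorphically onto $P$. They thus define sections over $P$, and every section arises in this way. The $K$-conjugacy class of the section is constant on each component of $(\mathcal T/K)^P$.

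The interior of the disc of $v$ meets $Z^P$ only if $P\le\bar E_v$. An element $p\in P$ then acts on this disc as the identity, a non-trivial rotation or a reflection, according to the type of $q_v(p)$. If $P$ is rotational at $v$, the centre of the disc is isolated in $Z^P$, so it is all of $Z^P$. Hence $P$ fixes no other apex and has no lift.

If $P$ is tame, then $Z^P$ consists of $(\mathcal T/K)^P$, some whole discs and some diameters. In particular a section exists. The two ends of a diameter give two sections with values in $E(H)$. They agree on $P\cap\ker q_v$, and on the other coset they differ by a factor $h^{nj}$. The embedding $E(H)\le D_\infty\times D^k$ shows that they are conjugate by $h^{nj/2}$. Connectedness of $Z^P$ now gives (b).

A subgroup of odd prime order would be tame and would embed in $G$, contrary to (D). So all finite subgroups are $2$-groups. The last assertion of (a) follows from the first, because subgroups of finite $2$-groups are subnormal.
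\end{proof}

If $R\le D$ is trivial or generated by a reflection, then $q_v^{-1}(R)$ has a section with values in $E(H)$, and so it is tame. We also need the following observation. Suppose that a tame group $U$ has index $2$ in a group $P$ that is rotational at $v$. Then
\begin{equation}\label{half}
q_v(P)=q_v(U)\times\gp{c^{n/2}},
\end{equation}
because $q_v(U)$ is trivial or generated by a reflection.

\begin{lemma}\label{class}
The group $\bar G$ belongs to $\HH$.
\end{lemma}
\begin{proof}
\emph{Condition} (D). A finite subgroup embeds in $G$ or in some $\bar E_v$, and hence in a power of $D$. Let $E\le\bar G$ be infinite and virtually cyclic. By Lemma \ref{lift}(a), $E_0$ is tame. It suffices to extend a lift $\varphi$ of $E_0$ to a homomorphism $E\to G$, and then to apply (D) to its image.

If $E=E_0\rtimes\gp e$, then $f\mapsto\varphi(f^e)$ is a lift, so it is conjugate to $\varphi$. We send $e$ to a conjugating element. If $E=P_1*_{E_0}P_2$, we extend $\varphi$ to each $P_i$. For a tame $P_i$ we use a suitable conjugate of its lift. If $P_i$ is rotational at $v$, put $Q=q_v^{-1}(q_v(E_0))$. By \eqref{half}, $P_i\le Q\times\gp{h^{n/2}}$. We project $P_i$ to the tame group $Q$ and use a suitable lift of $Q$.

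\emph{Condition} (N). Let $g_i=g^{f^i}$, and let $E=\gp{g_0,\dots,g_6}$ be virtually cyclic. Put
$$P=\gp{g_0,\dots,g_5},\qquad P'=P^f,\qquad M=\gp{g_1,\dots,g_5}.$$
By Lemma \ref{alg}(c) we may assume that $P$ is finite, and we must prove \eqref{law}. It suffices to find lifts of $P$ and $P'$ that agree on $M$ and whose images generate a virtually cyclic group. Indeed, by Lemma \ref{lift}(b) the images of $g_0,\dots,g_6$ are then successive conjugates under one element of $G$. So they satisfy \eqref{law}, and the lifts are injective on $M$.

Let $E$ be finite. If $E$ is tame, we restrict its lift. Suppose that it is rotational at $v$. If $P$ is rotational, then both $P$ and $P'$ are rotational at $v$, so $f$ fixes $v$ and $\gp{g,f}$ is finite. If $P$ is tame, then $q_v(P)$ and $q_v(P')$ are generated by distinct reflections, so $q_v(M)=1$. Sections over $P$ and $P'$ with values in $E(H)$ then agree on $M$, as required.

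Let $E$ be infinite. Then it has dihedral type, and the tame subgroup $U=E_0$ has the following properties:
\begin{equation}\label{U}
M\le U,\qquad g_0,g_6\text{ normalize }U,\qquad g_0^2,g_6^2\in U.
\end{equation}
If $U\gp{g_0}$ and $U\gp{g_6}$ are tame, they have lifts that agree on $U$, and we are done. We reduce to this case by changing $g_0$, $g_6$ and $f$, while keeping $g_1,\dots,g_5$, $U$ and \eqref{U}.

Suppose that $U\gp{g_0}$ is rotational at $v$. The group $\gp{g_0,\dots,g_4}$ is conjugate to $M$ and hence tame. Together with \eqref{half}, this shows that $q_v(U)=\gp e$ for a reflection $e$, that $q_v(g_0)=ec^{n/2}$, and that $q_v(g_i)=1$ for $1\le i\le4$. Finally, $q_v(g_5)$ is $1$ if $P$ is tame and $e$ otherwise.

We claim that there is $y\in\bar E_v$ with $q_v(y)=c^{n/4}$, all of whose coordinates are rotations of order dividing $4$, and which commutes with those of $g_1,\dots,g_5$ that lie in $\ker q_v$. Start with $y=h^2$, and replace $y$ by $yy^{g_i}$ for each such $g_i$ in turn. This kills the coordinates in which $g_i$ is a reflection and squares the others. After $j\le5$ steps, raise the result to the power $n/2^{j+3}$. This proves the claim.

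Every commutator with $y^{\pm1}$ in $\bar E_v$ is central of order at most $2$. Put $z=[g_5,y^{-1}]$. The elements
$$g_0^y,\ g_1,\ \dots,\ g_5,\ g_6z^f$$
are successive conjugates under $y^{-1}f$. If $P$ is tame, then $z=1$. Otherwise $P'$ is rotational at $f^{-1}v$, so $U\gp{g_6}$ fixes this apex and commutes with $z^f$. Thus \eqref{U} still holds. Also $q_v(g_0^y)=e$, so $U\gp{g_0^y}$ is tame.

The new groups $P$ and $P'$ are now tame. If the new $U\gp{g_6}$ is rotational, we apply the same change to the reversed sequence. This time $z=1$, so the other end is not affected.
\end{proof}

\section{Auxiliary groups}

Put $\lambda=\varepsilon_0/2L$. Our relators come from the following lemma. It is essential that its bounds depend only logarithmically on $r$.

\begin{lemma}\label{word}
Let $G\in\HH$ have a $\sigma$-controlled action, let $o\in X$, and let $0<r\le1\le\sigma$. Suppose that $\|u\|\ge r$, $E(u)=\gp u$ and $x,t\notin\gp u$, and that $u,x,t$ move $o$ by at most $\sigma$. Put $R=\sigma\log_2(4\sigma/r)$.

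{\rm(a)} There is $w\in t\gp{u,x}$ with $E(w)=\gp w$, $|wo-o|=O(R)$ and $\sigma\le\lambda\|w\|$, such that $\gp w$ is not conjugate to $\gp u$, and any two distinct conjugates of $\gp w$ or $\gp u$ have axes with overlap at most $\lambda\|w\|$.

{\rm(b)} For some $j$ the element $xu^jxu^{-j}$ has infinite order and moves $o$ by $O(R)$.
\end{lemma}
\begin{proof}
For a suitable $k=O(\sigma/r)$ the segment $[o,u^ko]$ passes within $O(\sigma)$ of $Y_u$. Every point of this segment is within $O(\sigma\log_2 2k)$ of one of the points $o,uo,\dots,u^ko$. These points are equidistant from $Y_u$, so $o$ is within $O(R)$ of $Y_u$.

Call the translates of $Y_u$ \emph{lines}. They correspond to the cosets of $\gp u$. Two distinct lines have trivial common stabilizer. By \eqref{over} their overlap is $O(\sigma)$, so they can stay $O(R)$-close only along a length $O(R)$.

Let $M$ be a large absolute constant and $q=\lceil200/\lambda\rceil$. Choose integers $m_i$ with $\bigl|m_i\|u\|-(q+i)MR\bigr|\le R$ for $1\le i\le q$, and put
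$$w=tu^{m_1}xu^{m_2}x\cdots xu^{m_q}.$$
For $1\le i\le q$ let $p_i$ be the prefix of this word that precedes $u^{m_i}$, and extend by $p_{i+q}=wp_i$ to all $i\in\Z$. The segment $I_i=[p_io,p_{i+1}o]$ lies within $O(R)$ of the line $Y_i=p_iY_u$. For $1\le i\le q$ it has length $(q+i)MR+O(R)$. Consecutive lines are distinct, since $x,t\notin\gp u$. Hence the Gromov products at the junctions of the $I_i$ are $O(R)$.

These errors do not depend on $M$. For large $M$, stability of local quasi-geodesics shows that $w$ has infinite order and that the $I_i$ follow $Y_w$ in order, up to errors $O(R)$. Also $\|w\|\ge q^2MR$ and $|wo-o|\le3q^2MR$. The same argument, with two segments in each period, proves (b).

Suppose that $Y_w$ and $fY_w$ have overlap greater than $200qMR$. Take two consecutive segments $I_i,I_{i+1}$ in the middle of the overlap. If some $fI_j$ runs along $I_i$ for more than $O(R)$, then $fY_j=Y_i$. Consecutive lines are distinct in both chains. So $I_i$ has the same ends as some $fI_j$ up to $O(R)$, and $I_{i+1}$ has the same ends as $fI_{j\pm1}$. Comparing lengths gives $j\equiv i\pmod q$ and excludes the minus sign. Therefore $fw^{(j-i)/q}$ stabilizes both $Y_i$ and $Y_{i+1}$, and so $f\in\gp w$. In particular $E(w)=\gp w$.

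Likewise, a line whose overlap with $Y_w$ exceeds $200qMR$ would coincide with two consecutive $Y_i$, which is impossible. Since $200qMR\le\lambda\|w\|$, this proves (a).
\end{proof}

An \emph{$r$-marked group} is a quadruple $(G,X,o,u)$ such that:
\begin{itemize}
\item $G\in\HH$ has a $\sigma_1$-controlled action on $X$, and $o\in X$;
\item all elements of infinite order have stable length at least $r$;
\item $u\in G$ has infinite order, $E(u)=\gp u$ and $|uo-o|\le1$.
\end{itemize}
Below $0<r\le1/2$ and $\Lambda=\log_2(1/r)$. In each construction the new base point is the image of the old one.

\begin{lemma}\label{hnn}
Let $G\in\HH$, and let $a,b\in G$ have the same finite order and satisfy $a^2=b^2$. Suppose that either $a=b=1$, or $\gp a$ and $\gp b$ are not conjugate. Put $G'=\gp{G,t\mid a^t=b}$.

{\rm(a)} The group $G'$ belongs to $\HH$.

{\rm(b)} Suppose that $(G,X,o,u)$ is $r$-marked, that $bo=o$, and that the orbit $\gp ao$ has diameter at most $1$. Then $X$ embeds isometrically and equivariantly in a space with a $\sigma_2$-controlled action of $G'$, where $\sigma_2\ge\sigma_1$ is absolute. Elements of infinite order still have stable length at least $r$. Moreover $E(u)=\gp u$ in $G'$ and $|to-o|\le\sigma_2$.
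\end{lemma}
\begin{proof}
(a) The group $G'$ is hyperbolic. It acts on its Bass--Serre tree with finite cyclic edge stabilizers.

We first check that the conclusion of Lemma \ref{alg}(b) holds in $G'$. Elements of finite order are conjugate into $G$. On $G$, conjugacy in $G'$ is the equivalence relation generated by conjugacy in $G$ and by $a^i\sim b^i$. Even $i$ give nothing new. If $a\ne1$ and an element is conjugate in $G$ to $a^i$ or $b^i$ with $i$ odd, then $\pm i$ is well defined modulo the order of $a$. This follows from Lemma \ref{alg}(b) and the hypothesis on $\gp a$ and $\gp b$. The relations $a^i\sim b^i$ preserve this invariant, which proves the assertion.

Let $E\le G'$ be virtually cyclic. If $E$ fixes a vertex, then (D) holds for it. Otherwise $E$ preserves a line of the tree and $E_0$ fixes this line, so $E_0$ is cyclic. Fix an embedding $E_0\to\gp c$; we extend it to a homomorphism $E\to D$. If $E=E_0\rtimes\gp e$, then $e$ centralizes or inverts $E_0$, and we send $e$ to $1$ or $d$. If $E=P_1*_{E_0}P_2$, we extend the embedding to each $P_i$. For $|E_0|\le2$ this is clear, as $P_i$ is abelian of order at most $4$. For $|E_0|\ge4$, embed $P_i$ in $D^k$, choose a coordinate faithful on $E_0$, and adjust it by an automorphism of $D$. This proves (D).

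For (N), Lemma \ref{alg}(c) lets us assume that $\gp{g_0,\dots,g_5}$ is finite. Then $g$ fixes $y,hy,\dots,h^5y$ for some vertex $y$. If $h$ is elliptic, it fixes the midpoint of $[y,hy]$, so $\gp{g,h}$ is conjugate into $G$ and (N) in $G$ applies. If $h$ is hyperbolic, then $g$ and $g^h$ fix a common edge of its axis. They therefore generate the same subgroup, and $\gp{g,h}$ is virtually cyclic.

(b) For every coset $g\gp a$ in $G$ add to $X$ a point $gv$, joined by unit segments to the points of $g\gp ao$. The space $X$ is isometrically embedded and $1$-dense in the resulting space $X^+$. So $X^+$ is $\delta'$-hyperbolic with $\delta'=\sigma_1+10$. Take a copy of $X^+$ for each coset of $G$ in $G'$. For each coset $g\gp a$ in $G'$, join $gv$ to $gto$ by a \emph{bridge} of length $\beta=1000\delta'$. The copies are joined in the pattern of the Bass--Serre tree. Hence the resulting space is again $\delta'$-hyperbolic, and $G'$ acts on it properly and cocompactly.

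Let $S$ move $y$ and $z$ by at most $500\delta'$, with $\gp S$ not virtually cyclic. The segment $[y,z]$ contains no midpoint of a bridge, since $S$ would fix that midpoint. So we may assume that the segment lies in the union of $X^+$ and the adjacent halves of bridges. If some $s\in S$ is outside $G$, then one midpoint separates $[y,z]$ from $s[y,z]$, whence $|y-z|\le1000\delta'$. If $S\subset G$, we project $y$ and $z$ to $X$ and obtain $|y-z|=O(1)$ from \eqref{acyl}. Thus the action is $\sigma_2$-controlled for an absolute $\sigma_2\ge\beta+1\ge|to-o|$.

An element of infinite order is either conjugate into $G$ or has stable length at least $\beta$. Finally, non-trivial powers of $u$ fix only one vertex of the tree, so $E(u)\le G$.
\end{proof}

\begin{lemma}\label{absorb}
The following holds for all $r$ below an absolute constant. Let $G\in\HH$ have a $\sigma_2$-controlled action in which elements of infinite order have stable length at least $r$. Let $u$ have infinite order, $E(u)=\gp u$ and $|uo-o|\le1$. Let $x,t\notin\gp u$ move $o$ by at most $\sigma_2$. Then there is a torsion-free normal subgroup $K$ with $t\in\gp{u,x}K$, and an $r^2$-marked group $(G/K,\bar X,\bar o,\bar u)$ with a $1$-Lipschitz equivariant map $X\to\bar X$.
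\end{lemma}
\begin{proof}
Take $w$ from Lemma \ref{word}(a). Let $\RR$ be the conjugacy class of $\gp w$, and put $\varepsilon=L/\|w\|$. By the choice of $\lambda$, condition \eqref{cond} holds for $\RR$. It still holds after adding the class of $\gp{u^N}$ with $N$ large. In particular $\varepsilon\le1$.

By Lemma \ref{class}, $\bar G\in\HH$. By Lemma \ref{surv}, $E(\bar u)=\gp{\bar u}$ is infinite. Since $\|w\|=O(\Lambda)$, Lemma \ref{est} bounds the non-zero stable lengths in $\bar X$ below by a positive absolute multiple of $r/\Lambda$. This exceeds $r^2$ for small $r$. The relation $w=1$ expresses $t$ through $u$ and $x$.
\end{proof}

The next step restores the bound $r$. Choose an absolute constant $C_0\ge2$ such that the elements given by Lemma \ref{word} for the parameters $\sigma_1$ and $r^2$ move $o$ by at most $C_0\Lambda$.

\begin{lemma}\label{power}
The following holds for all $r$ below an absolute constant and all $n\ge n_0(r)$. Let $(G,X,o,u)$ be $r^2$-marked, and let some $x\notin\gp u$ move $o$ by at most $1$. Put
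$$\RR=\{\gp{h^n}: h\text{ primitive},\ \|h\|\le1\}.$$
Then \eqref{cond} holds for some $\varepsilon\le1/2$, and for this $\varepsilon$:

{\rm(a)} if $y$ has infinite order, $|yo-o|\le C_0\Lambda$, and $E(y)$ contains no member of $\RR$, then $\bar y$ has infinite order, $E(\bar y)$ is the image of $E(y)$, and $|\bar y\bar o-\bar o|\le1$;

{\rm(b)} $(\bar G,\bar X,\bar o,\bar w)$ is $r$-marked for some $w\in G$;

{\rm(c)} every $g\in G$ with $|go-o|\le1$ has finite order in $\bar G$.
\end{lemma}
\begin{proof}
By properness and cocompactness, $\RR$ consists of finitely many classes. By Lemma \ref{alg}(a), distinct members have distinct groups $E(H)$. For $y$ as in (a), let $\RR'$ be the class of $\gp{y^N}$, where $N$ is a large multiple of $n$; this subgroup is normal in $E(y)$.

By \eqref{over}, both $\Delta(\RR)$ and $\Delta(\RR\cup\RR')$ are $O(\Lambda)$. So the first inequality of \eqref{cond} holds for these families with $\varepsilon=1/(C_1\Lambda)$, where $C_1\ge C_0$ is absolute. The second holds as soon as $nr^2\ge LC_1\Lambda$. Now (a) follows from Lemma \ref{surv}.

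An element of infinite order and stable length at most $1$ lies in some $E(H)$, $H\in\RR$. This proves (c), and it allows us to take $l=1$ in Lemma \ref{est}. The non-zero stable lengths in $\bar X$ are therefore at least $\kappa/(C_1\Lambda)$, which exceeds $r$ for small $r$. By Lemma \ref{class}, $\bar G\in\HH$.

Finally, take $w$ from Lemma \ref{word}(a) with $t=x$. Since $E(w)=\gp w$ and $\|w\|>1$, part (a) applies to $w$. This proves (b).
\end{proof}

We now fix $r$ for which Lemmas \ref{absorb} and \ref{power} hold, and put $n_0=\max(2^8,n_0(r))$.

\section{The proof of Theorem \ref{t1}}

Let $G_0=D*\gp{s\mid s^2=1}$. This hyperbolic group embeds in $D*\Z$, so it belongs to $\HH$ by Lemma \ref{hnn}(a). It acts on its Bass--Serre tree $X_0$, with edges of length $1/2$. Edge stabilizers are trivial, so the action is $2$-controlled (take $\delta$ very small). Let $o$ be the vertex fixed by $D$, and let $u_0=cs$. This element is neither a proper power nor conjugate to its inverse, so $E(u_0)=\gp{u_0}$. Thus $(G_0,X_0,o,u_0)$ is $r$-marked, and $|so-o|=1$.

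We construct $r$-marked groups $(G_k,X_k,o,u_k)$, epimorphisms $G_k\to G_{k+1}$ that are injective on finite subgroups, and equivariant $\frac12$-Lipschitz maps $X_k\to X_{k+1}$. Images are denoted by the same letters. At every stage $c$ fixes $o$, and $s$ is an involution moving $o$ by at most $1$. So $s$ can always serve as the element $x$ in Lemmas \ref{absorb} and \ref{power}.

To obtain $G_1$, apply Lemma \ref{absorb} to $G_0$ with $t=d$, and then apply Lemma \ref{power}. In $G_1$ we have $d\in\gp{c,s}$.

Let $a_1,a_2,\dots$ be a sequence in which every element of $G_0$ occurs infinitely often. Suppose that $G_k$, $k\ge1$, has been constructed. Call stage $k$ \emph{active} if the following hold in $G_k$:
\begin{itemize}
\item $a_k^2\in\gp c$;
\item $a_k$ is not conjugate into $\gp c$;
\item the orbit $\gp{a_k}o$ has diameter at most $1$.
\end{itemize}
At an active stage put $a=a_k$. Its order divides $n$ by (D), so there is $b\in\gp c$ of the same order with $b^2=a^2$. At other stages put $a=b=1$. Apply Lemma \ref{hnn}, then Lemma \ref{absorb} with $t$ the stable letter, and then Lemma \ref{power}. The result is $(G_{k+1},X_{k+1},o,u_{k+1})$. The map $G_k\to G_{k+1}$ is onto, since $t\in\gp{u_k,s}$ in $G_{k+1}$. It is injective on finite subgroups, since both kernels are torsion-free.

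Let $G$ be the direct limit of the $G_k$. It contains $D$ and is generated by $c$ and the involution $s$. If $G$ were finite, it would be finitely presented and so equal to some $G_k$. This is impossible, because $u_k$ has infinite order.

The displacement of $o$ by any fixed element of $G_0$ tends to zero as $k\to\infty$. By Lemma \ref{power}(c), each element eventually has finite order, and by (D) this order divides $n$. So $G$ has exponent $n$. Every finite subgroup of $G$ is the isomorphic image of a finite subgroup of some $G_k$. This proves properties 1 and 4.

Suppose that some element of $G$ is not conjugate into $\gp c$, and choose one of least order. Its square is conjugate into $\gp c$, so we may assume that the square lies in $\gp c$. Let $a\in G_0$ be a preimage of this element. Then every sufficiently large $k$ with $a_k=a$ is active, and $a$ is conjugate into $\gp c$ in $G_{k+1}$. This is a contradiction.

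If $c^i$ and $c^j$ are conjugate in $G$, then they generate the same subgroup and are conjugate in some $G_k$. Lemma \ref{alg}(b) gives $i\equiv\pm j\pmod n$. Conversely, $d$ inverts $c$. This proves property 2.

Since $c^i=d\cdot dc^i$, every element is a product of two involutions. All involutions are conjugate to $c^{n/2}$, and every non-trivial normal subgroup contains one. Hence $G$ is simple. Theorem \ref{t1} is proved.

\section{The proof of Theorem \ref{t2}}

The following lemma shows that a relation $h^n=1$ can be lifted to any central extension without killing central elements.

\begin{lemma}\label{central}
Let $h$ be a primitive element of a group in $\HH$, and let $\tilde E$ be an extension of $E=E(h)$ with central kernel. Then some preimage of $h^n$ generates a normal subgroup of $\tilde E$.
\end{lemma}
\begin{proof}
Embed $E$ in $D_\infty\times D^k$. The elements all of whose coordinates are rotations form an abelian subgroup containing all squares. Tildes will denote preimages in $\tilde E$. For commuting $y,z\in E$, the central element $\{y,z\}=[\tilde y,\tilde z]$ does not depend on the preimages, and it is bimultiplicative on abelian subgroups.

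Put $g=h^2$, and let $e\in E$ have finite order. Then $e^{n/2}$ is central in $E$ and $e^n=1$. Therefore
$$\{g,e^2\}^{n/4}=\{g,e^{n/2}\}=\{h,e^{n/2}\}^2=\{h,e^n\}=1.$$
Put $\gamma=[\tilde g,\tilde e]$. Since $\gamma\gamma^{\tilde e}=\{g,e^2\}$, it follows that
\begin{equation}\label{inv}\tilde e\text{ inverts }\gamma^{n/4}.\end{equation}
The element $[g,e]$ agrees with $h^{-4}$ in the coordinates where $e$ is a reflection, and it is trivial in the others.

Let $e\in E_0$. Then $[g,e]^{n/4}=1$, so $\gamma^{n/4}$ is central, and \eqref{inv} gives $\gamma^{n/2}=1$. The commutator $[\gamma,\tilde g]$ is central of order dividing $n/4$. Hence
$$(\tilde g^{\,n/2})^{\tilde e}=(\tilde g\gamma)^{n/2}
=\tilde g^{\,n/2}\gamma^{n/2}[\gamma,\tilde g]^{\frac n4(\frac n2-1)}=\tilde g^{\,n/2}.$$
So every preimage of $h^n$ commutes with the preimage of $E_0\gp h$. This settles the cyclic type.

For the dihedral type take $e\notin E_0\gp h$. This element has finite order, and $\gamma^{-n/4}$ is a preimage of $h^n$. By \eqref{inv} and the previous paragraph, it generates a normal subgroup.
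\end{proof}

Let $F=F_m$ have basis $a_1,\dots,a_m$ and act on its Cayley tree. With $o=1$ and $u=a_1$ it is an $r$-marked group. Apply Lemma \ref{power} repeatedly with $x=a_2$. This is legitimate: $a_2\notin\gp{a_1}$, and after the first step $a_2$ has order $n$, as the abelianization shows. We obtain $r$-marked groups $G_k=F/R_k$ with marked elements $u_k$ and families $\RR_k$. All relators are $n$-th powers, and the limit has exponent $n$ as in Section 5. Hence $\bigcup_kR_k=F^n$, and $F^n/[F,F^n]$ is the direct limit of the groups $C_k=R_k/[F,R_k]$.

The group $\tilde G_k=F/[F,R_k]$ is an extension of $G_k$ with central kernel $C_k$. By Lemma \ref{central}, we can assign to each $H\in\RR_k$, equivariantly under conjugation, a subgroup $\tilde H\le\tilde G_k$ that maps isomorphically onto $H$. Write $K=R_{k+1}/R_k$ as a free product as in Lemma \ref{sc}(c), and let $\tilde K$ be generated by the subgroups $\tilde H$ of its factors. Then $\tilde K$ maps isomorphically onto $K$. Every member of $\RR_k$ is $K$-conjugate to a factor, so $\tilde K$ contains all the $\tilde H$ and is normal. Therefore $R_{k+1}/[F,R_k]=C_k\times\tilde K$, and
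$$C_{k+1}\simeq C_k\oplus K/[K,G_k].$$
Again by Lemma \ref{sc}(c), $K/[K,G_k]$ is the direct sum of the groups $H/[H,E(H)]$, one for each conjugacy class in $\RR_k$. Such a summand is $\Z$ if $E(H)$ has cyclic type and $\Z/2\Z$ if it has dihedral type.

It remains to see that both types occur infinitely often. The cyclic type occurs at every step, since $\gp{u_k^n}\in\RR_k$. For large $k$, the element $z=a_1^{n/2}$ is an involution of $G_k$ moving $o$ by at most $1$. Lemma \ref{word}(b) gives an element $y=zu_k^jzu_k^{-j}$ of infinite order with $|yo-o|\le C_0\Lambda$, and $z$ inverts $y$. If $E(y)$ contains a member of $\RR_k$, the dihedral type occurs at step $k$. Otherwise, by Lemma \ref{power}(a), $y$ has infinite order in $G_{k+1}$ and moves $o$ by at most $1$. Then the dihedral type occurs at step $k+1$. Thus
$$F^n/[F,F^n]\simeq\Z^{(\omega)}\oplus(\Z/2\Z)^{(\omega)}.$$

Finally, a central element of $B(m,n)$ comes from a central element of some $G_k$. The latter lies in $E(u_k)=\gp{u_k}$, and it is trivial because $E(u_k)\ne G_k$. So $F^n/[F,F^n]$ is the whole centre of $F/[F,F^n]$. Theorem \ref{t2} is proved.

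\end{document}
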